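\documentclass{amsart}

\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{MT}{Main Theorem}

\newcommand{\Aspace}{\mathcal{A}}
\newcommand{\Gspace}{\mathcal{G}}
\newcommand{\Talg}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ztwo}{\mathbb{Z}[\tfrac12]}
\newcommand{\Zsix}{\mathbb{Z}[\tfrac16]}

\begin{document}

\title[Horizontal chords, torsion coefficients and KZ]{Horizontal chords, torsion coefficients \\ and the Knizhnik--Zamolodchikov monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field of odd characteristic, the number of independent finite type invariants of integral homology spheres grows subexponentially with the degree. In characteristic at least $5$ the connected trivalent graphs with $2n$ vertices span a space of dimension $O(n^2)$. The description of the invariants by trivalent graphs, known over $\Q$, holds over $\Z[1/6]$ for $n\leq 16$. The proof rests on an elementary induction, which divides only by $2$, for bringing two legs of a Jacobi diagram close together. The same induction shows that, for every simple Lie algebra $\g$ and every $m$, the generic KZ representation of the braid group on the $\mathrm{Aut}(\g)$-invariants of $\g^{\otimes m}$ is irreducible.
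\end{abstract}

\maketitle

The Kontsevich integral, the LMO invariant and Wheeling all require denominators that grow with the degree, so they say little about invariants with torsion coefficients. Kricker's combinatorial treatment of Wheeling \cite{Kr} was aimed at new ways into this theory and into the monodromy of the Knizhnik--Zamolodchikov equations. This paper gives a short manipulation of Jacobi diagrams which yields information about both torsion and monodromy.

\section{The theorem, and the modules and maps it involves}

We begin with the statement. The notation is explained in the rest of the section.

\begin{MT}
Let $n\geq 1$, and let $p(\cdot)$ be the partition function.
\begin{enumerate}
\item[(a)] The module $\Aspace^c_n\otimes\Zsix$ is generated by $\lfloor (n-1)^2/12+1/2\rfloor+1$ elements, and $\Aspace^c_n\otimes\Ztwo$ is generated by $p(n-1)$ elements.
\item[(b)] The module $\Gspace_{2n}\otimes\Zsix$ is generated by $\exp(O(n^{3/4}))$ elements, and $\Gspace_{2n}\otimes\Ztwo$ is generated by $\exp(o(n))$ elements.
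\item[(c)] For $n\leq 16$, the surgery map $\Aspace_n\otimes\Zsix\to\Gspace_{2n}\otimes\Zsix$ is an isomorphism of free modules.
\end{enumerate}
\end{MT}

\subsection{The groups $\Aspace_n$ and $\Gspace_k$.}\label{groups}

Let $\Aspace_n$ be the abelian group generated by vertex-oriented trivalent graphs with $2n$ vertices, modulo the AS and IHX relations \cite{BN}. Let $\Aspace_n^c$ be the summand generated by connected graphs. Then $\bigoplus\Aspace_n$ is the symmetric algebra on $\bigoplus\Aspace^c_n$.

Let $\Gspace_k$ be the $k$th graded quotient of the Goussarov--Habiro filtration on the free abelian group generated by oriented integral homology $3$-spheres. The invariants of degree at most $k$ with values in an abelian group $E$, taken modulo those of smaller degree, embed in $\mathrm{Hom}(\Gspace_k,E)$. So part (b) bounds the number of invariants over all fields of odd characteristic at once.

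We'll use two published results.
\begin{itemize}
\item Surgery along graphs defines a surjection $\Aspace_n\otimes\Ztwo\to\Gspace_{2n}\otimes\Ztwo$, and $\Gspace_{2n+1}\otimes\Ztwo=0$ (Garoufalidis, Goussarov and Polyak \cite{GGP}; see also Habiro \cite{H}).
\item This surjection becomes an isomorphism over $\Q$ (Le \cite{Le}, with the comparison of filtrations in \cite{GGP}).
\end{itemize}

\subsection{The modules $F(m)$ and four operations.}

Fix a commutative ring $R$ containing $\frac12$. For a finite set $S$, let $F(S)$ be the $R$-module generated by connected Jacobi diagrams whose legs are labelled bijectively by $S$, modulo AS and IHX. We write $F(m)$ when $|S|=m$, and just $F$ when the labels are clear. From now on \emph{vertex} means trivalent vertex. The modules are graded by the number of vertices.

The operations we need are these.
\begin{itemize}
\item The {\bf transposition} $s_{ij}$ exchanges the labels $i$ and $j$.
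\item The {\bf fork} $\mu_{ij}$ ends a leg, always called $z$, at a new vertex carrying two new legs $i$ and $j$.
\item The {\bf chord} $T_{ij}$ adds an edge between the legs $i$ and $j$. It creates two vertices.
\item The {\bf join} $\delta_y$ ends two legs at a new vertex carrying one new leg $y$.
\end{itemize}
The IHX relation on the added edge reads
\begin{equation}\label{ihx}
T_{ij}(1-s_{ij})\Psi=\pm\,\mu_{ij}\delta_z\Psi,
\end{equation}
where $\delta_z$ joins the legs $i$ and $j$ of $\Psi$.

We also use a standard consequence of IHX, the {\bf invariance relation}: if the end of an edge is attached in turn to each edge leaving a subdiagram, with coherent orientations, the results sum to zero.

\subsection{Vogel's algebra $\Lambda$.}\label{lambdarecall}

Let $\Lambda\subset F(3)$ consist of the totally antisymmetric elements. A diagram with $2d+1$ vertices has degree $d$. Inserting $\lambda\in\Lambda$ at a vertex of a connected diagram gives a result independent of the vertex. This makes $\Lambda$ a commutative algebra which acts on connected diagrams having a vertex, and the action commutes with the four operations \cite{V}.

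Only $\frac12$ is needed here. Indeed, let $u_{ij}\in F(4)$ be $\lambda$ with a fork on the legs $i,j$, suitably signed. Invariance gives $\sum_{j\neq i}u_{ij}=0$ for each $i$, and so $2(u_{12}-u_{34})=0$. This moves $\lambda$ from a vertex to its neighbour.

An {\bf $n$-ladder} consists of two rails joined by $n$ parallel rungs, and has four legs. Joining the two ends of one rail gives an element $x_n\in\Lambda$ of degree $n$. The triangle is denoted $t$. With the usual signs $x_1=2t$ and $x_2=t^2$. We fix the sign of a chord by $T_{ij}\mu_{ij}=t\mu_{ij}$. The invariance relation then gives, for each leg $i$,
\begin{equation}\label{sumrule}
\sum_{j\neq i}T_{ij}=2t .
\end{equation}

Let $\Lambda_0$ be the subalgebra generated by $t$ and the $x_n$. We'll use the following results.
\begin{itemize}
\item[(K1)] Over $\Zsix$, the algebra $\Lambda_0$ is spanned by the monomials $t^ix_{2n+1}^jx_{2n+3}^k$ with $n\geq1$ and $i,j,k\geq 0$. In degree $d$ there are $\lfloor d^2/12+1/2\rfloor+1$ different ones (Kneissler \cite[Section 1]{K2}).
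\item[(K2)] Over $\Q$, these monomials are linearly independent for $d\leq15$. This is a computation with Vogel's characters, reported in the same section of \cite{K2}.
\item[(V)] Over $\Q$, insertion into the theta graph is an isomorphism from the degree $n-1$ part of $\Lambda$ to $\Aspace_n^c\otimes\Q$ (Vogel \cite{V}).
\end{itemize}
Kneissler conjectured that $\Lambda=\Lambda_0$, and checked this rationally through degree $12$. The Main Theorem requires the integral statement $F(3)=\Lambda_0$, which we'll prove over $\Ztwo$.

\subsection{The KZ representation.}

Let $\g$ be a complex simple Lie algebra, identified with its dual by the Killing form. Let $\Omega_{ij}$ be the Casimir tensor acting on factors $i$ and $j$ of $\g^{\otimes m}$, and put
\[
I_m=(\g^{\otimes m})^{\mathrm{Aut}(\g)} .
\]
If $\g$ has no outer automorphisms, for example if $\g=E_8$, this is the whole space of invariant tensors. The connection
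\[
d-\frac{h}{2\pi i}\sum_{j<k}\Omega_{jk}\,d\log(z_j-z_k)
\]
gives a representation of the braid group on $m$ strands on $I_m$.

\begin{thm}\label{kz}
For every $\g$ and every $m\geq2$, the operators $\Omega_{ij}$ and the permutations generate $\mathrm{End}(I_m)$. The KZ representation on $I_m$ is irreducible for all $h$ outside a discrete subset of $\mathbb{C}$.
\end{thm}

\section{Outline of the paper}

The mechanism is the following. A path with three vertices between two legs is antisymmetric in those legs, up to shorter paths. A chord is symmetric in its legs, up to a fork. An induction plays these two facts against each other. It shows that every connected diagram can be built by chords and forks from totally antisymmetric ones.

A related generation statement for the colour factors of $SU(N)$ gauge theory was assumed by Naculich \cite{N}, who asked for a proof at all loop orders. The ladder calculation in Section \ref{ladders} is a version of calculations of Vogel \cite[Section 5]{V} and Kneissler \cite{K1}, arranged so that it also works in characteristic $3$.

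\begin{itemize}
\item Section \ref{paths} proves the statement about paths between legs, Theorem \ref{close}.
\item Section \ref{threefour} applies it to diagrams with three and four legs.
\item Section \ref{spheres} deduces the Main Theorem.
\item Section \ref{monodromy} proves Theorem \ref{kz}.
\end{itemize}

These results fall short of the central question for knots, whether rational Vassiliev invariants detect orientation (see \cite{MO,Ku}). That question involves diagrams with arbitrarily many legs, and it is not settled here. The method also says nothing about $2$-torsion, and it does not decide whether $\Aspace_n$ has odd torsion for large $n$.

\section{Short paths between legs.}\label{paths}

\subsection{The statement.}

\begin{defn}
Let $i,j\in S$ be distinct. Write $N_d(i,j)\subset F(S)$ for the span of the diagrams in which some path from leg $i$ to leg $j$ passes through at most $d$ vertices. Put
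\[
N(i)=\sum_{j\neq i}N_2(i,j),\qquad N=\sum_iN(i).
\]
\end{defn}

The third edge at a vertex of a path will be called a {\bf side edge}. A side edge may lead anywhere, including back to the path. Each of its ends is counted and moved separately.

\begin{thm}\label{close}
Suppose that $|S|\geq3$, and let $x,y\in S$ be distinct. Then
\[
\mathrm{(i)}\ \ N=N(x),\qquad
\mathrm{(ii)}\ \ F=N+N_3(x,y),\qquad
\mathrm{(iii)}\ \ (1+s_{xy})F\subset N.
\]
\end{thm}

\subsection{Four local lemmas.}

\begin{lem}\label{reverse}
$(1+s_{xy})N_3(x,y)\subset N_2(x,y)$.
\end{lem}

\begin{proof}
Consider a path with three vertices. By IHX, exchanging two consecutive side edges changes the diagram by an element of $N_2(x,y)$. Exchanging $x$ and $y$ amounts to reversing the order of the three side edges and the orientations of the three vertices. Modulo $N_2(x,y)$ this is multiplication by $(-1)^3$.
\end{proof}

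\begin{lem}\label{peel}
Suppose that $|S|\geq 3$, and let $y,a\in S$ be distinct.
\begin{enumerate}
\item[(a)] $F(S)=\delta_yF+\sum_{k}\mu_{yk}F$.
\item[(b)] $N_2(y,a)\subset T_{ya}F+\sum_k\mu_{yk}F$.
\item[(c)] $N_3(y,a)\subset \delta_yN+N(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a diagram, and cut out the vertex next to $y$, so that its other two edges become legs.

Suppose that this disconnects the diagram. Then $y$ was attached to a separating edge. The invariance relation, applied to one side of that edge, moves $y$ onto the legs of that side. So the diagram lies in $\sum_k\mu_{yk}F\subset N(y)$, and all three claims hold for it.

Otherwise the diagram is $\delta_y\Psi$ with $\Psi$ connected, which proves (a). In this case neither of the other two edges at the vertex separates. So if $y$ and $a$ are attached at adjacent vertices, deleting an edge between those vertices leaves a connected diagram. This proves (b). Finally, a path with three vertices from $y$ to $a$ gives a path with two vertices between two legs of $\Psi$. This proves (c).
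\end{proof}

\begin{lem}\label{tripod}
Let $x,a,b$ be distinct labels. Then
\[
T_{ab}\,N(x)\subset N(x)
\qquad\text{and}\qquad
\mu_{ab}\bigl(N(x)+N_3(x,z)\bigr)\subset N(x).
\]
\end{lem}

\begin{proof}
A short path from $x$ to a leg which the operation does not touch is still short afterwards. In each remaining case the new diagram contains a tripod: a central vertex with three disjoint arms, ending at $x$, $a$ and $b$. The arms carry at most three side edges altogether. For the chord, at most two are on the arm of $x$, and the other is at the far end of the chord. For the fork, all of them are on the arm of $x$.

Apply IHX to the edge of the arm of $x$ which meets the centre. This moves the nearest side edge onto one or other of the remaining arms. Repeat until the arm of $x$ has no side edges. In each resulting term, one of the other two arms has at most one side edge. The path from $x$ along that arm has at most two vertices.
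\end{proof}

\begin{lem}\label{join}
Let $x,y,a$ be distinct labels. Then
\[
\delta_yN(x)\subset N(x)+N_3(x,y)
\qquad\text{and}\qquad
\delta_yN_3(x,a)\subset N_3(x,a).
\]
\end{lem}

\begin{proof}
A path ending at one of the two joined legs continues through one more vertex to $y$. Other paths are unchanged.
\end{proof}

\subsection{The proof of Theorem \ref{close}.}

We induct on the number $v$ of vertices, treating all $S$ with $|S|\geq 3$ together. There are no such diagrams with $v=0$. Assume the theorem for fewer than $v$ vertices.

({\it Forks.}) First we show that $\mu_{ab}\Psi\in N(x)$ whenever it has $v$ vertices. This is clear if $x\in\{a,b\}$, so suppose not.

If $|S|\geq4$, then $\Psi$ has at least three legs and $v-1$ vertices. Thus $\Psi\in N(x)+N_3(x,z)$, and Lemma \ref{tripod} applies. If $|S|=3$, then $\Psi$ has just the legs $x$ and $z$. The invariance relation moves $a$ across $\Psi$ onto the leg $x$, giving an element of $N_1(x,a)$.

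({\it Chords.}) Next let $a,b\neq x$, and let $\Psi$ have $v-2$ vertices. Write
\[
2\,T_{ab}\Psi=T_{ab}(1+s_{ab})\Psi+T_{ab}(1-s_{ab})\Psi .
\]
By induction $(1+s_{ab})\Psi\in N=N(x)$, so the first term lies in $N(x)$ by Lemma \ref{tripod}. The second term is a fork, by Equation \ref{ihx}, and so it lies in $N(x)$ too. By Lemma \ref{peel}(b), forks and chords span $N$. This proves (i).

({\it Changing the pair of legs.}) Let $x,y,a$ be distinct. Use Lemma \ref{peel}(c), then (i) for $v-1$ vertices, then Lemma \ref{join}:
\[
N_3(y,a)\ \subset\ N+\delta_yN\ =\ N+\delta_yN(x)\ \subset\ N+N_3(x,y).
\]
By symmetry, the submodule $N+N_3(i,j)$ is the same for any two pairs which share a leg. It is therefore the same for all pairs.

({\it Conclusion.}) Choose $a\notin\{x,y\}$. By Lemma \ref{peel}(a), any element with $v$ vertices is congruent modulo $N$ to some $\delta_y\Psi$. By induction $\Psi\in N(x)+N_3(x,a)$. Lemma \ref{join} and the previous step give
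\[
\delta_y\Psi\ \in\ N(x)+N_3(x,y)+N_3(x,a)\ =\ N+N_3(x,y).
\]
This proves (ii), and (iii) follows from Lemma \ref{reverse}. \qed

\begin{cor}\label{words}
If $|S|\geq3$, then $N$ is spanned by the elements
\[
T_{i_1j_1}\cdots T_{i_rj_r}\,\mu_{ab}\Psi,\qquad r\geq0,\quad \Psi\in F(|S|-1).
\]
\end{cor}

\begin{proof}
Lemma \ref{peel}(b) and the splitting of $2T_{ab}\Psi$ used above give $N=\sum T_{ab}N+\sum\mu_{ab}F$. Now induct on the number of vertices.
\end{proof}

\section{Diagrams with three and four legs.}\label{threefour}

\subsection{Three legs.}

\begin{prop}\label{threelegs}
$F(3)=\Lambda$. In positive degree it is spanned by $t\Lambda$ and by $\delta_yN$, where $N\subset F(4)$.
\end{prop}

\begin{proof}
On $F(3)$, Equation \ref{sumrule} gives $T_{ij}=t$. A fork $\mu_{ab}\Psi$ is antisymmetric in $a$ and $b$. Moving $a$ across $\Psi$ shows that it is also antisymmetric in $a$ and the third leg. So, by induction on the degree, the submodule $N\subset F(3)$ is totally antisymmetric.

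For any $\Phi\in F(3)$, the element $(1+s_{xy})\Phi$ lies in this submodule, by Theorem \ref{close}(iii). It is also fixed by $s_{xy}$, so it is zero. Thus $F(3)=\Lambda$.

Now let $\Psi$ be a two-legged diagram with a vertex, and cut out the vertex next to $z$. If this disconnects $\Psi$, then one side has no legs, and $\Psi=0$ by the invariance relation. Otherwise $\Psi=\delta_z\lambda$ with $\lambda\in\Lambda$, and $\mu_{ab}\Psi=\pm2t\lambda$ by Equation \ref{ihx}. So in positive degree the submodule $N\subset F(3)$ lies in $t\Lambda$. Theorem \ref{close}(ii) and Lemma \ref{peel}(c) finish the proof.
\end{proof}

\subsection{Ladders.}\label{ladders}

In this subsection $R$ is a field of characteristic different from $2$. On $F(4)$, Equation \ref{sumrule} gives $T_{12}=T_{34}$, and likewise for the other pairings. So there are just three chord operators,
\[
T_1=T_{23},\quad T_2=T_{13},\quad T_3=T_{12},\qquad\text{with}\quad T_1+T_2+T_3=2t.
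\]
Relabelling the legs permutes them.

Let $M_n\subset F(4)$ be the $\Lambda_0$-span of the ladders with at most $n$ rungs, with all labellings. Let $M=\bigcup M_n$. Note that $M_1$ is the $\Lambda_0$-span of the trees.

Joining any two legs of an $n$-ladder gives an element of $\Lambda_0$. The two ends of a rail give $\pm x_n$. Two legs at the same end of the ladder give $\pm t^n$. Two diagonally opposite legs give a combination of these, by IHX on the last rung. Hence
\begin{equation}\label{closeladder}
\delta_yM\subset\Lambda_0
\qquad\text{and}\qquad
T_{ij}(1-s_{ij})M\subset M_1,
\end{equation}
where the second inclusion comes from Equation \ref{ihx}.

\begin{lem}\label{ladderlemma}
$T_iM_n\subset M_{n+1}$ for all $i$ and $n$.
\end{lem}

\begin{proof}
A chord applied to a tree gives a $2$-ladder or $t$ times a tree. This is the case $n=1$.

Let $w$ be a labelled $2$-ladder, that is, a wheel with four legs. By IHX it is symmetric in its legs modulo $M_1$. For $n\geq2$ put $\ell_n^i=T_i^{n-2}w$.

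Suppose that the lemma is known below $n$. Then, modulo $M_{n-1}$, every $n$-ladder is $\pm\ell^i_n$ for some $i$, and relabelling permutes $\ell_n^1,\ell_n^2,\ell_n^3$ as it permutes the $T_i$. We carry along the further claim that at least one of the following holds modulo $M_{n-1}$:
\[
(\mathrm{E}_n)\ \ \ell_n^1\equiv\ell_n^2\equiv\ell_n^3,
\qquad\qquad
(\mathrm{Z}_n)\ \ \ell_n^1+\ell_n^2+\ell_n^3\equiv0 .
\]
Certainly $(\mathrm{E}_2)$ holds. The congruences below are modulo $M_n$.

If $(\mathrm{E}_n)$ holds, then $T_i\ell_n^j\equiv\ell^i_{n+1}$ for all $i,j$, which proves the lemma for $n$. Summing over $i$ gives $(\mathrm{Z}_{n+1})$.

Suppose instead that $(\mathrm{Z}_n)$ holds, and let $\{i,j,k\}=\{1,2,3\}$. Equation \ref{closeladder} gives $T_i\ell_n^j\equiv T_i\ell_n^k$. Therefore
\[
T_i\ell^j_n\equiv-\tfrac12\,\ell^i_{n+1},
\]
which again proves the lemma for $n$. Applying $T_1+T_2+T_3=2t$ to $\ell^j_n$ now gives
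\[
3\,\ell^j_{n+1}\equiv\ell^1_{n+1}+\ell^2_{n+1}+\ell^3_{n+1}\qquad\text{for each } j.
\]
In characteristic $3$ this is $(\mathrm{Z}_{n+1})$. In any other characteristic it gives $(\mathrm{E}_{n+1})$.
\end{proof}

\subsection{Generators over $\Ztwo$.}

\begin{prop}\label{generate}
Over $\Ztwo$ we have $F(3)=\Lambda_0$.
\end{prop}

\begin{proof}
The quotient $F(3)/\Lambda_0$ is finitely generated in each degree, and its formation commutes with change of coefficients. So it is enough to work over $\mathbb{F}_p$ for each odd prime $p$.

We induct on the degree $d$, the case $d=0$ being trivial. By Proposition \ref{threelegs} we need only consider $\delta_y\Phi$, where $\Phi\in N\subset F(4)$ has $2d$ vertices. By Corollary \ref{words}, $\Phi$ is a combination of words in chords applied to forks $\mu_{ab}\lambda$, with $\lambda\in F(3)$ of degree less than $d$. These forks lie in $M_1$, by induction. Lemma \ref{ladderlemma} gives $\Phi\in M$, and Equation \ref{closeladder} gives $\delta_y\Phi\in\Lambda_0$.
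\end{proof}

\section{The proof of the Main Theorem.}\label{spheres}

\subsection{Part (a).}

Consider a connected trivalent graph with $2n$ vertices. If it has an edge from a vertex to itself, it vanishes over $\Ztwo$ by AS. Otherwise, cut out a vertex which is a leaf of a spanning tree. What remains is a connected three-legged diagram of degree $n-1$.

So $\Aspace^c_n\otimes\Ztwo$ is a quotient of the degree $n-1$ part of $F(3)=\Lambda_0$. There are at most $p(n-1)$ monomials of that degree in $t,x_3,x_4,\ldots$. Over $\Zsix$ we can use the smaller spanning set (K1).

\subsection{Part (b).}

Suppose that the connected part in degree $k$ is generated by $a_k$ elements, over either ring. By the surjection of Section \ref{groups}, $\Gspace_{2n}$ is generated over that ring by $g_n$ elements, where
\[
\sum_{n\geq0}g_nq^n=\prod_{k\geq1}(1-q^k)^{-a_k}.
\]
With $a_k=p(k-1)$ the product converges for $|q|<1$, so $g_n=\exp(o(n))$.

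With $a_k=O(k^2)$, put $q=e^{-\varepsilon}$. The logarithm of the product is
\[
\sum_{j\geq1}\frac1j\sum_{k\geq1}a_ke^{-jk\varepsilon}
=O\Bigl(\sum_{j\geq1}\frac{1}{j\,(j\varepsilon)^3}\Bigr)=O(\varepsilon^{-3}).
\]
Thus $\log g_n\leq n\varepsilon+O(\varepsilon^{-3})$. Now take $\varepsilon=n^{-1/4}$.

\subsection{Part (c).}

Let $k\leq16$. By (K2) and (V), the generators of $\Aspace^c_k\otimes\Zsix$ found in part (a) are linearly independent over $\Q$, so they form a basis. The symmetric algebra on free modules is free. Hence $\Aspace_n\otimes\Zsix$ is free for $n\leq16$.

The surgery map is onto. Its kernel is torsion, because the map is injective over $\Q$. A free module has no torsion, so the kernel is zero. \qed

\section{The proof of Theorem \ref{kz}.}\label{monodromy}

Take $R=\mathbb{C}$. A Jacobi diagram with $m$ labelled legs determines an element of $I_m$ in the usual way \cite{BN}. Under this evaluation $T_{ij}$ becomes $\Omega_{ij}$, up to sign, and $t$ becomes a nonzero scalar.

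Let $\Talg_m\subset\mathrm{End}(I_m)$ be the algebra generated by the $\Omega_{ij}$ and the transpositions. These generators are self-adjoint for the inner product given by a compact real form of $\g$. So $I_m$ is a semisimple $\Talg_m$-module.

\subsection{Forks generate.}

\begin{lem}\label{connectedspan}
For $m\geq2$, the space $I_m$ is spanned by connected diagrams.
\end{lem}

\begin{proof}
First allow disconnected diagrams, including components which are single edges. Their values span the algebra generated by the bracket and the metric under tensor product, permutation and contraction. Schrijver's theorem \cite{S} says that such an algebra of tensors on a Euclidean space consists of all the invariants of its stabilizer in the orthogonal group. For the compact real form, that stabilizer is the automorphism group. So diagrams span $I_m$.

Components with no legs are scalars, and components with one leg are zero. It remains to merge two components $\Phi$ and $\Psi$. Choose a leg $i$ of $\Phi$ and a leg $j$ of $\Psi$. Then $\Omega_{ij}^2(\Phi\otimes\Psi)$ is the value of a connected diagram.

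Let $\pi$ be the projection onto the $\g$-invariants in the tensor factors belonging to $\Phi$. It is a polynomial in the Casimir operator of those factors, and so in their $\Omega_{kl}$. It therefore preserves the span of the connected diagrams.

For $u,v\in\g$ acting on leg $i$, the expression $\pi(\mathrm{ad}_u\mathrm{ad}_v\Phi)$ is an invariant bilinear function of $u$ and $v$. So it is the Killing form $(u,v)$ times a fixed tensor. The Casimir operator is $1$ on $\g$, which identifies this tensor as $\Phi/\dim\g$. Hence
\[
\pi\,\Omega_{ij}^2(\Phi\otimes\Psi)=\frac{1}{\dim\g}\,\Phi\otimes\Psi. \qedhere
\]
\end{proof}

Let $m\geq3$. Equation \ref{sumrule} shows that $tF(m)\subset N$. Lemma \ref{connectedspan} and Corollary \ref{words} therefore give
\begin{equation}\label{cyclic}
I_m=\Talg_m\cdot\mu_{12}I_{m-1}.
\end{equation}

\subsection{The induction.}

The space $I_2$ is a line. Let $m\geq 3$, and assume that $I_{m-1}$ is a simple $\Talg_{m-1}$-module.

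By Equation \ref{ihx}, a multiple $e$ of $\Omega_{12}(1-s_{12})$ is the projection onto $\mu_{12}I_{m-1}$. Identify this subspace with $I_{m-1}$, whose legs are $z,3,\ldots,m$. The algebra $e\Talg_me$ acts on it and contains:
\begin{itemize}
\item the permutations of $3,\ldots,m$, and the $\Omega_{kl}$ with $k,l\geq3$;
\item the operators $\Omega_{zk}$, which come from $\Omega_{1k}+\Omega_{2k}$;
\item the operator $\Omega_{z3}s_{z3}$, which is a nonzero multiple of $es_{23}e$.
\end{itemize}
For the last item, note that $\delta_zs_{23}\mu_{12}$ is the diagram with two vertices consisting of a transposition and one chord.

We claim that $e\Talg_me$ also contains $s_{z3}$. The operator $\Omega$ is diagonalizable on $\g\otimes\g$, and it is invertible on $S^2\g$. Indeed, up to a common scale, its eigenvalues there lie among $\alpha$, $\beta$, $\gamma$ and $2(\alpha+\beta+\gamma)$, where $(\alpha,\beta,\gamma)$ are Vogel's parameters \cite{V,LM}:
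\[
\mathfrak{sl}_n:(-2,2,n),\qquad
\mathfrak{so}_n\ (n\geq5):(-2,4,n-4),\qquad
\mathfrak{sp}_{2n}:(-2,1,n+2),
\]
and $(-2,a+4,2a+4)$ with $a\in\{-\frac23,1,2,4,8\}$ for the exceptional algebras. None of these eigenvalues is zero.

So the transposition is $-1$ on the kernel of $\Omega$, and is $\Omega^{-1}(\Omega s)$ on its image. It is thus a polynomial in $\Omega$ and $\Omega s$, which proves the claim. Consequently $e\Talg_me$ contains $\Talg_{m-1}$, and acts irreducibly on $eI_m$.

Now write $I_m$ as a direct sum of simple $\Talg_m$-modules. By Equation \ref{cyclic}, $e$ is nonzero on each summand. The images of the summands under $e$ decompose $eI_m$ as an $e\Talg_me$-module, so there is only one summand. Burnside's theorem gives $\Talg_m=\mathrm{End}(I_m)$.

\subsection{Passing to the monodromy.}

The monodromy matrices are entire functions of $h$. At $h=0$ the standard generators $\sigma_i$ of the braid group act as transpositions. The standard generators of the pure braid group act as $A_{ij}=1+h\Omega_{ij}+O(h^2)$.

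So finitely many words in the entire functions $\sigma_i$ and $(A_{ij}-1)/h$ form a basis of $\mathrm{End}(I_m)$ at $h=0$. Their determinant is a nonzero entire function. For every $h\neq0$ at which it does not vanish, the monodromy generates $\mathrm{End}(I_m)$. \qed

\end{document}
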